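\documentclass[12pt]{amsart}
\usepackage{a4wide,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\hf}{\tfrac12}
\title[The spectral gap of the periodic KPZ equation]{The delta Bose gas with zero particles and the spectral gap of the periodic KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
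\begin{document}
\begin{abstract}
We study the generator of the KPZ equation on a circle of length $L$, viewed as the attractive Bose gas with delta-function interactions and zero particles. Using commuting Baxter operators on the space of Brownian bridges, we show that every nonzero eigenvalue comes from a solution of the Bethe ansatz equations with infinitely many roots. We deduce that the spectral gap is asymptotic to $\gamma_*L^{-3/2}$, where $\gamma_*=6.509\ldots$ is the constant predicted by Gwa and Spohn.
\end{abstract}
\maketitle

\section{Introduction}\label{sect1}

The Bose gas on the circle with delta-function interactions was solved by Lieb and Liniger \cite{LL}. Emsiz, Opdam and Stokman \cite{EOS} derived the Bethe ansatz equations of its generalizations to affine root systems, and showed that every joint eigenfunction of the conserved integrals satisfies them. For repulsive coupling, completeness is due to Dorlas \cite{Do} in type $A$ and to Emsiz \cite{E} in general. All these results concern a positive integer number of particles.

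The attractive gas with $n$ particles describes the $n$th moments of the stochastic heat equation, whose logarithm solves the Kardar-Parisi-Zhang (KPZ) equation \cite{Ka}. The shape of the KPZ interface is a Markov process, and its generator is the Hamiltonian of the gas at $n=0$. At this value there is no Weyl group and no plane wave expansion, and the operator is not self-adjoint. Brunet and Derrida \cite{BrD} continued the ground state energy to non-integer $n$ by the replica method, see also \cite{BD2}. The relaxation of the interface, however, is governed by the excited states.

The basic question about these states is the size of the spectral gap. Gwa and Spohn \cite{GS} approached it through the Bethe ansatz for the totally asymmetric exclusion process, and found a gap $6.509\ldots\times L^{-3/2}$. Their computation was extended to partial asymmetry by Kim \cite{Ki}, simplified by Golinelli and Mallick \cite{GM}, and extended to the higher eigenvalues by Prolhac \cite{P1}. These derivations are not rigorous, and they apply to the KPZ equation only through universality; see \cite{P2} for a survey.

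For the KPZ equation itself, the published estimate is the diffusive lower bound $2\pi^2L^{-2}$ of Gubinelli and Perkowski \cite{GP2}. The order $L^{-3/2}$ is mentioned as a heuristic in \cite{GK}. The time scale $L^{3/2}$ has been established for related questions, namely the fluctuations of the height \cite{BL}, \cite{DGK}, \cite{ACS} and the mixing time of the totally asymmetric exclusion process \cite{SS}.

In this paper we derive the Bethe ansatz equations for the generator of the periodic KPZ equation, for every $L$ and every nonzero eigenvalue. We then prove the prediction of Gwa and Spohn, with the exponent and the constant. We also show that every limit point of the rescaled spectrum belongs to the explicit family found in \cite{GS}, \cite{P1}. The proofs work directly in the continuum and use no continuation in $n$.

Several ingredients have known antecedents. Our Baxter operators are transition operators of the O'Connell-Yor polymer \cite{OY} on a cylinder, and are analogous to those of Pasquier and Gaudin \cite{PG} for the Toda chain. Their commutativity rests on the periodic Pitman transform of Corwin, Gu and Sorensen \cite{CGS}. Our Wronskian relation is the continuum form of the functional Bethe equation for the exclusion process \cite{PM}, and we prove it by a change of variables of Nicolai's type \cite{Ni}. The exponential interaction between Brownian paths that appears in this proof is familiar from the stationary measure of the open KPZ equation \cite{BD1}. Non-intersecting Brownian bridges were connected to KPZ fluctuations in finite volume by Mallick and Prolhac \cite{MP}.

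The paper is organized as follows. In Section \ref{sect2} we formulate the spectral problem and state the main results. In Sections \ref{sect3} and \ref{sect4} we construct the Baxter operators and prove their Wronskian relation, which leads in Section \ref{sect5} to the Bethe ansatz equations. Sections \ref{sect6} and \ref{sect7} contain the a priori estimates which exclude unexpected slow modes. In Section \ref{sect8} we take the limit $L\to\infty$ of the Bethe ansatz equations. In Section \ref{sect9} we use the impenetrable Bose gas to show that eigenvalues of order $L^{-3/2}$ exist. In Section \ref{sect10} we determine the slowest one.

\section{The spectral problem}\label{sect2}

In this section we recall the basic properties of the KPZ semigroup and state the main results.

Let $\mathbb{T}=\R/L\Z$, with distance $|x-y|$. We identify continuous real functions on $\mathbb{T}$ modulo constants with functions of mean zero. Let $\PP$ be the law of the standard Brownian bridge on this space. Let $Z$ solve the stochastic heat equation
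\begin{equation}\label{SHE}
\partial_tZ=\hf\partial_x^2Z+Z\xi,\qquad Z_0=e^h,
\end{equation}
in the It\^o sense, where $\xi$ is space-time white noise. Then $h_t=\log Z_t$ is the solution of the KPZ equation, and $\partial_xh_t$ solves the stochastic Burgers equation. Modulo constants, $h_t$ is a Markov process with invariant measure $\PP$, see \cite{BG}, \cite{FQ}. We write $P_t=e^{t\cL}$ for its semigroup on $L^2(\PP)$.

Let $\Pi$ be the orthogonal projection onto the constants and $H=\ker\Pi$. For $p\in\frac{2\pi}{L}\Z$ let $H_p\subset H$ consist of the functions of momentum $p$, so that $\phi(h(\cdot+x))=e^{ipx}\phi(h)$. Put $J\phi(h)=\phi(-h)$. Let $\cL_0$ be the Ornstein-Uhlenbeck generator of the linear equation $\partial_th=\frac12\partial_x^2h+\xi$, and put $\cE(\phi)=\|(-\cL_0)^{1/2}\phi\|^2$. The operator $\cL_0$ has compact resolvent and spectral gap $2\pi^2L^{-2}$.

We use the following two known facts:
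\begin{equation}\label{known}
P_t^*=JP_tJ,\qquad \|P_t\phi\|^2+2\int_0^t\cE(P_s\phi)\,ds\le\|\phi\|^2 .
\end{equation}
They hold for the Galerkin truncations of the Burgers equation, whose generators are the sum of $\cL_0$ and a skew-symmetric operator anticommuting with $J$. They pass to the limit because the stationary truncations converge in law to the solution defined by \eqref{SHE}; see \cite{GJ}, \cite{GP1}, \cite{GP2}.

It follows that $P_t$ is compact for $t>0$. Indeed, let $\phi_i\to0$ weakly. By Fatou's lemma there is an $s<t$ for which $\cE(P_s\phi_i)$ is bounded along a subsequence. Along this subsequence $P_s\phi_i$, and hence $P_t\phi_i$, tends to zero in norm. The spectrum of $\cL$ therefore consists of isolated eigenvalues of finite multiplicity, and the spectral gap is
\[
\gamma(L):=-\lim_{t\to\infty}\frac1t\log\|P_t-\Pi\|=-\sup\{\re\Lambda \mid \Lambda\in\operatorname{spec}(\cL|_H)\}.
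\]

\begin{defi}\label{Bethepair}
A Bethe pair of energy $\Lambda$ and momentum $p$ is a pair of entire functions $Q^\pm$ with the following properties.\\
{\bf (a)} $Q^\pm(z)\to1$ as $z\to\infty$ in every half-plane $\re z\ge c$.\\
{\bf (b)} For some $\zeta\in\C^\times$,
\begin{equation}\label{Wr}
Q^+(z-\hf)Q^-(-z-\hf)-Q^+(z+\hf)Q^-(-z+\hf)=\zeta e^{Lz^2/2}.
\end{equation}
{\bf (c)} $\log Q^\pm(x)=\mp ip\,x^{-1}-\Lambda x^{-2}+O(x^{-3})$ as $x\to+\infty$.
\end{defi}

\begin{thm}\label{main1}
Let $L>0$. Every eigenvalue of $\cL$ on $H_p$ is the energy of a Bethe pair of momentum $p$.
\end{thm}

Theorem \ref{main1} is proved in Section \ref{sect5}.

\begin{rema}
On functionals $\int\psi(x_1,\dots,x_n)\prod_jZ(x_j)\,dx$ the generator of \eqref{SHE} acts through $\frac12\Delta+\sum_{i<j}\delta(x_i-x_j)$. Up to the center of mass and a factor $-\frac12$, this is the type $A_{n-1}$ Hamiltonian of \cite{EOS} with $k=-1$ and period $L$. In terms of $Q(z)=\prod_j(z-\lambda_j)$, its Bethe ansatz equations are
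\begin{equation}\label{BAE}
Q(\lambda+1)=-e^{L\lambda}Q(\lambda-1)\qquad\text{whenever } Q(\lambda)=0.
\end{equation}
The eigenvalue $\frac12\sum_j\lambda_j^2$ is the coefficient of $-z^{-2}$ in $\log Q(z)$. Functions of $h$ modulo constants are the functionals of $Z$ of degree $n=0$. Evaluating \eqref{Wr} at $z=\lambda\pm\frac12$ shows that $Q^+$ and $Q^-$ satisfy the same equations \eqref{BAE}.
\end{rema}

We next describe the equations obtained as $L\to\infty$. For $|\im\nu|<\pi$ put $w_\nu(y)=\log(1+e^{\nu-y^2/2})$ and
\[
F_0(\nu)=\frac1{2\pi}\int_\R w_\nu\,dy=-\frac{\operatorname{Li}_{3/2}(-e^\nu)}{\sqrt{2\pi}},\qquad
F_2(\nu)=\frac1{4\pi}\int_\R y^2w_\nu\,dy=-\frac{\operatorname{Li}_{5/2}(-e^\nu)}{2\sqrt{2\pi}}.
\]
The zeros of $1+e^{\nu+z^2/2}$ are the points $\pm v_j$, where
\[
v_j=v_j(\nu)=\sqrt{2\pi i(2j+1)-2\nu},\qquad \re v_j>0\qquad(j\in\Z).
\]
We extend $F_0$, $F_2$ and $v_j$ by continuity to the closed strip $|\im\nu|\le\pi$.

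\begin{defi}
A limit solution is a triple $(\nu,A^+,A^-)$, with $|\im\nu|\le\pi$ and with finite sets $A^\pm\subset\Z$ of equal cardinality, such that
\begin{equation}\label{limBAE}
F_0(\nu)=\sum_{j\in A^+}v_j+\sum_{j\in A^-}v_j.
\end{equation}
Its energy is $E=F_2(\nu)+\frac16\sum_{j\in A^+}v_j^3+\frac16\sum_{j\in A^-}v_j^3$.
\end{defi}

There is a unique real $\mu_*$ with $F_0(\mu_*)=2\re v_0(\mu_*)$, see Section \ref{sect10}. We set
\begin{equation}\label{gammastar}
\gamma_*=\frac{\operatorname{Li}_{5/2}(-e^{\mu_*})}{2\sqrt{2\pi}}-\frac13\re\,(2\pi i-2\mu_*)^{3/2}.
\end{equation}
Numerically $\mu_*=3.5156\ldots$ and $\gamma_*=6.509\ldots$; this is the constant of \cite{GS}, \cite{GM}. Our main result is the following.

\begin{thm}\label{main2}
{\bf (i)} The spectral gap of the periodic KPZ equation satisfies
\[
\lim_{L\to\infty}L^{3/2}\gamma(L)=\gamma_*.
\]
{\bf (ii)} Let $L\to\infty$ along a sequence, and let $\Lambda_L$ be an eigenvalue of $\cL$ on $H_{p_L}$ such that $L^{3/2}\re\Lambda_L$ is bounded. Then there is a limit solution $(\nu,A^+,A^-)$ such that, along a subsequence,
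\[
L^{3/2}\Lambda_L\to E(\nu,A^+,A^-),\qquad \frac{Lp_L}{2\pi}=\sum_{j\in A^+}j-\sum_{j\in A^-}j .
\]
{\bf (iii)} For every sequence $L\to\infty$, every $\nu$ which belongs to some limit solution arises in {\bf (ii)} for a suitable choice of eigenvalues.
\end{thm}

Parts {\bf (ii)}, {\bf (iii)} and {\bf (i)} are proved in Sections \ref{sect8}, \ref{sect9} and \ref{sect10} respectively. The proof also shows that for large $L$ the slowest modes have momentum $\pm2\pi/L$.

Two converse statements are not proved here. We do not show that at fixed $L$ every Bethe pair gives an eigenvalue. Moreover, if two limit solutions with different energies happened to share the same $\nu$, part {\bf (iii)} would not show that both energies are attained.

\section{Baxter operators}\label{sect3}

In this section we construct a commuting family of Markov operators on $L^2(\PP)$ with explicit kernels.

Write $g_L(u)=(2\pi L)^{-1/2}e^{-u^2/2L}$. The Brownian loop measure $W$ on $C(\mathbb{T})$ is the image of $g_L(0)\,dc\,\PP(db)$ under $(c,b)\mapsto c+b$. Let $m(x,a)$ be continuous on $\mathbb{T}\times\R$, with continuous derivative $\partial_am<0$. For a Brownian motion $B$ on $[0,L]$ consider
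\begin{equation}\label{SDE}
d\varphi=m(x,\varphi)\,dx+dB .
\end{equation}

\begin{lem}\label{loop}
Equation \eqref{SDE} has at most one solution with $\varphi(L)=\varphi(0)$. The law of this solution, on the event that it exists, is
\begin{equation}\label{density}
\exp\Bigl(\int m\,d\varphi-\frac12\int m^2dx\Bigr)\Bigl(1-e^{\int\partial_am\,dx}\Bigr)W(d\varphi),
\end{equation}
where the first integral is an It\^o integral.
\end{lem}
\begin{proof}
Since $\partial_am<0$, the solution $\varphi^a$ with initial value $a$ exists on all of $[0,L]$. The map $a\mapsto\varphi^a(L)-a$ has derivative $e^{\int\partial_am}-1<0$, so it is a diffeomorphism onto an open interval. For $\theta$ in this interval let $\varphi_\theta$ be the solution with increment $\theta$.

Let $F$ be bounded and continuous on $C[0,L]$, with bounded support. Apply Girsanov's theorem to $\varphi^a$ and change variables from $a$ to $\theta$. For almost every $\theta$ this gives
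\[
\E[F(\varphi_\theta);\ \varphi_\theta\text{ exists}]=g_L(\theta)\int_\R\E\bigl[(FD)(a+\beta+\theta x/L)\bigr]da.
\]
Here $\beta$ is a Brownian bridge starting at $0$, and $D$ is the density in \eqref{density}. It remains to check that both sides are continuous in $\theta$.

On the left this follows by dominated convergence, since $\varphi_\theta$ leaves the support of $F$ near the ends of the interval. On the right we may replace $m$ by a bounded function. The integrand is then continuous in probability. It is also bounded in $L^2$, because $\beta$ is a Brownian motion with drift $-\beta(x)/(L-x)$ and $\int_0^L|\beta(x)|(L-x)^{-1}dx$ has Gaussian tails.
\end{proof}

For two loops $h,\varphi$ put
\[
X=\int e^{h-\varphi}dx,\quad \rho=\frac{e^{h-\varphi}}{X},\quad V=\int\Bigl(\rho-\frac1L\Bigr)^2dx,\quad S=\frac12\int\rho\,d(h+\varphi).
\]
Under $\PP\otimes\PP$ the sum $h+\varphi$ is independent of $h-\varphi$. Given $h-\varphi$, the Wiener integral $S$ is therefore a centered Gaussian of variance $V/2$. The variables $X^{\pm1}$ and $V$ have moments of all orders. It\^o's formula for $e^{h-\varphi}$, integrated around the circle, gives
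\begin{equation}\label{Ito}
\int e^{h-\varphi}d\varphi=X(S+\hf),\qquad \int e^{h-\varphi}dh=X(S-\hf).
\end{equation}

\begin{defi}
For $u\in\R$ let $R(u)$ be the integral operator on $L^2(\PP)$ with kernel
\[
R(u;h,b)=\frac{2\sinh(u/2)}{u}\exp\bigl(uS(h,b)-\hf u^2V(h,b)\bigr).
\]
Let $\cK$ be the compression to $H$ of the integral operator with kernel $-\log X(h,b)$.
\end{defi}

These operators commute with translations, $\cK$ is Hilbert-Schmidt, and $R(0)=\Pi$. Conditioning on $h-b$ gives
\begin{equation}\label{HS}
\E\bigl[R(u;h,b)^2\bigm|h-b\bigr]=\Bigl(\frac{2\sinh(u/2)}u\Bigr)^2.
\end{equation}
The same Gaussian computation shows that $u\mapsto R(u)$ is smooth in Hilbert-Schmidt norm. The substitution $(h,b)\mapsto(-b,-h)$ fixes $X$ and $V$ and changes the sign of $S$. Hence
\begin{equation}\label{adj}
R(u)^*=JR(-u)J,\qquad \cK^*=J\cK J.
\end{equation}

For a loop $\beta$ define an operator on $C(\mathbb{T})$ by
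\begin{equation}\label{Gu}
G_u^\beta f(x)=\int_0^Le^{\beta(x)-\beta(x-s)+u(1/2-s/L)}f(x-s)\,ds.
\end{equation}
The substitution $s\mapsto L-s$ shows that its transpose is $G_{-u}^{-\beta}$. For $u\ne0$ and $Y(x)=\beta(x)-ux/L$, the operator $G_u^\beta/2\sinh(u/2)$ is the inverse of $e^Y\partial e^{-Y}$ on periodic functions.

\begin{prop}\label{Baxter}
{\bf (i)} Let $h$ and $\beta$ be independent with law $\PP$. The joint law of $h$ and $\log G_u^\beta e^h$, modulo constants, is $R(u;h,b)\PP(dh)\PP(db)$. Both marginals equal $\PP$.\\
{\bf (ii)} $R(u)$ preserves $H$, and $\|R(u)|_H\|\le\min(1,|u|)$.\\
{\bf (iii)} The operators $R(u)|_H$ commute with each other and with $\cK$.
\end{prop}
\begin{proof}
{\bf (i)} Apply Lemma \ref{loop} with $m=e^{h(x)-a}$. Write $B=\beta-ux/L$, where $u$ has density $g_L$ and is independent of the bridge $\beta$. Equation \eqref{SDE} reads $e^B\partial e^{-B}e^\varphi=e^h$. A periodic solution exists if and only if $u>0$. In that case $e^\varphi$ is proportional to $G_u^\beta e^h$, and $X(h,\varphi)=u$.

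By \eqref{Ito}, the density \eqref{density} equals $Xe^{-X^2/2L}R(X;h,\varphi)$. For $\varphi=c+b$ we have $|dc|=dX/X$. This proves the first claim for almost all $u>0$, and for all $u\geq0$ by continuity. The reflection $x\mapsto-x$ gives it for $u<0$. Thus $R(u)1=1$, and $R(u)^*1=1$ by \eqref{adj}.

{\bf (ii)} By {\bf (i)}, $R(u)$ is a contraction preserving $H$. By \eqref{HS}, the squared Hilbert-Schmidt norm of $R(u)-\Pi$ is $4u^{-2}\sinh^2(u/2)-1$. This is at most $u^2$ for $|u|\le1$.

{\bf (iii)} We compute kernels modulo functions of $h$ alone and of $b$ alone. By {\bf (i)}, the kernel of $R(u)\cK$ is $-\E\log\int e^{-b}G_u^\beta e^h$. By \eqref{adj}, the kernel of $\cK R(u)$ is $-\E\log\int e^hG_{-u}^{\beta}e^{-b}$. They agree by transposition.

Next let $u_1<u_2$ be nonzero, and let $Y_i=\beta_i-u_ix/L$ be independent. Put $D=Y_1-Y_2$ and $I(x)=\int_{-\infty}^xe^D$. With $\widetilde Y_1=Y_1-\log I$ and $\widetilde Y_2=Y_2+\log I$, a direct computation gives
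\[
(e^{Y_1}\partial e^{-Y_1})(e^{Y_2}\partial e^{-Y_2})=(e^{\widetilde Y_1}\partial e^{-\widetilde Y_1})(e^{\widetilde Y_2}\partial e^{-\widetilde Y_2}).
\]
So it suffices to show that $(\widetilde Y_2,\widetilde Y_1)$ has the law of $(Y_1,Y_2)$, modulo constants. This is the invariance under the periodic Pitman transform \cite{CGS}, for which we include a proof.

The sum $Y_1+Y_2$ is unchanged and is independent of $D$. We must therefore show that $\widetilde D=2\log I-D$ has the law of $D$. The function $\eta=D-\log I$ is the periodic solution of $d\eta=-e^\eta dx+dD$. Moreover $d\widetilde D=e^\eta dx-d\eta$ and $\int e^\eta=u_2-u_1$.

Randomize $u_2-u_1$ so that $D/\sqrt2$ is a Brownian motion, restricted to the event $D(L)>D(0)$. Apply Lemma \ref{loop} to $\eta/\sqrt2$. Here $m$ does not depend on $x$, so $\int m\,d\varphi=-\frac12\int\partial_am\,dx$. The law of $\eta$ is thus invariant under $x\mapsto-x$. This reflection preserves $\int e^\eta$ and replaces $D(x)$ by $-\widetilde D(-x)$. Since $D(x)$ and $-D(-x)$ have the same law, the claim follows for almost every value of $u_2-u_1$. It follows for all values by continuity.
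\end{proof}

\section{The quantum Wronskian}\label{sect4}

Define entire families of operators on $H$ by
\begin{equation}\label{Qop}
\cQ^\pm(z)=\cK+\int_0^\infty e^{-zu-u^2/2L}R(\pm u)\,\frac{du}{2\sinh(u/2)}.
\end{equation}
The integral converges by Proposition \ref{Baxter}{\bf (ii)}.

\begin{thm}\label{opWr}
For all $z\in\C$,
\[
\cQ^+(z-\hf)\cQ^-(-z-\hf)-\cQ^+(z+\hf)\cQ^-(-z+\hf)=\sqrt{2\pi L}\,e^{Lz^2/2}\,\cK .
\]
\end{thm}
\begin{proof}
We may assume that $z$ is real. Put $e_z^\pm=\exp\bigl(-zX\pm XS-\frac12X^2(V+1/L)\bigr)$, a function of two loops. Given loops $h$ and $\chi$, apply Lemma \ref{loop} with
\[
m(x,a)=e^{h(x)-a}-e^{a-\chi(x)}+z.
\]
For this drift $\varphi^a(L)$ is bounded uniformly in $a$. A periodic solution therefore exists for every $B$, and \eqref{density} has total mass one. In $\frac12\int m^2$, the cross term of the two exponentials is $-X(h,\chi)$, which does not depend on $\varphi$. Using \eqref{Ito} we obtain, for almost all $(h,\chi)$,
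\begin{equation}\label{index}
\int\Bigl(e^+_{z-\frac12}(h,\varphi)e^-_{-z-\frac12}(\varphi,\chi)-e^+_{z+\frac12}(h,\varphi)e^-_{-z+\frac12}(\varphi,\chi)\Bigr)W(d\varphi)=e^{Lz^2/2}e^{-X(h,\chi)}.
\end{equation}

For $\epsilon>0$ let $\cQ_\epsilon^\pm(z)$ be the Hilbert-Schmidt operator on $L^2(\PP)$ with kernel
\[
\int_\R e^{-\epsilon c}e_z^\pm(h,b+c)\,dc=X(h,b)^{-\epsilon}\int_0^\infty u^\epsilon e^{-zu-u^2/2L}R(\pm u;h,b)\frac{du}{2\sinh(u/2)}.
\]
Put $\chi=b+c$ in \eqref{index} and integrate against $e^{-\epsilon c}dc$. We find that
\begin{equation}\label{epsWr}
\cQ_\epsilon^+(z-\hf)\cQ_\epsilon^-(-z-\hf)-\cQ_\epsilon^+(z+\hf)\cQ_\epsilon^-(-z+\hf)
\end{equation}
has kernel $\sqrt{2\pi L}\,e^{Lz^2/2}\Gamma(\epsilon)X^{-\epsilon}$.

Now let $\epsilon\to0$. Write $R=1+(R-1)$. Conditioning on $h-b$ shows that $X^{-\epsilon}(R-1)$ has $L^2$-norm $O(|u|e^{|u|})$, uniformly for $\epsilon\le1$. Hence $\cQ^\pm_\epsilon(z)-\epsilon^{-1}\Pi$ converges in Hilbert-Schmidt norm. Up to a multiple of $\Pi$, the limit is
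\[
-\log X+\int_0^\infty e^{-zu-u^2/2L}(R(\pm u)-\Pi)\frac{du}{2\sinh(u/2)},
\]
where $\log X$ stands for the operator with that kernel.

With respect to $L^2(\PP)=\C\oplus H$, the block of this limit on $H$ is $\cQ^\pm(z)$. Its off-diagonal blocks do not depend on $z$, so their contributions cancel in the compression of \eqref{epsWr} to $H$. The compression of $\Gamma(\epsilon)X^{-\epsilon}$ tends to $\cK$, which completes the proof.
\end{proof}

\section{The Bethe ansatz equations}\label{sect5}

In this section we recover the generator from the Baxter operators and prove Theorem \ref{main1}.

\begin{lem}\label{generator}
The operator $\cK$ maps $H_p$ into the domain of $\cL$. On $H_p$ we have
\[
R'(0)=-ip\,\cK,\qquad R''(0)=-(2\cL+p^2)\cK .
\]
Furthermore $\cK\cL\phi=\cL\cK\phi$ for all $\phi\in H_p$ in the domain of $\cL$.
\end{lem}
\begin{proof}
Let $\phi\in H_p$. Let $b_\epsilon$ be the convolution of $b$ with a smooth approximate identity, and put $f=e^{-b_\epsilon}$. The function
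\[
F_\epsilon(h)=\int\phi(b)\log X(h,b_\epsilon)\,\PP(db)
\]
depends only on $h$ modulo constants and has momentum $p$. Write $\rho_\epsilon=\rho(h,b_\epsilon)$ and $S_\epsilon=-\int e^hf'/\int e^hf$. By It\^o's formula, the drift of $\log\int Z_tf$ is
\[
\frac12\frac{\int Z_tf''}{\int Z_tf}-\frac12\frac{\int Z_t^2f^2}{(\int Z_tf)^2}.
\]
In the stationary state these terms have moments of all orders. So $F_\epsilon$ lies in the domain of $\cL$, and $\cL F_\epsilon$ is the integral of this drift against $\phi$.

Differentiating $F_\epsilon(h(\cdot+x))=e^{ipx}F_\epsilon(h)$ once and twice at $x=0$, we eliminate $f''$ and obtain
\[
ipF_\epsilon=\int\phi(b)S_\epsilon\,\PP(db),\qquad(2\cL+p^2)F_\epsilon=\int\phi(b)\Bigl(S_\epsilon^2-\int\rho_\epsilon^2\Bigr)\PP(db).
\]
By It\^o's formula $S_\epsilon=X(h,b_\epsilon)^{-1}\int e^{h-b_\epsilon}dh+\frac12$. By Burkholder's inequality and \eqref{Ito}, this tends to $S$ in $L^4(\PP\otimes\PP)$. The kernels of $R'(0)$ and $R''(0)$ are $S$ and $S^2-V+\frac1{12}$. Since $\cL$ is closed, the two formulas follow.

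By \eqref{adj}, the bounded operator $\cL\cK$ on $H_p$ has adjoint $J\cL\cK J$. By \eqref{known} this equals $\cL^*\cK^*$, which gives the last statement.
\end{proof}

We next give an inversion formula for the kernel $\log X$, which will be used twice. Let $\tau_1,\dots,\tau_m$ be independent with density $e^{-\tau}(1-e^{-\tau})/(\tau\log2)$ on $(0,\infty)$. Let $0<\alpha_j'\le\alpha_j$, and let $\Psi$ be a bounded function on $(0,\infty)^m$ which is invariant under dilations. Then
\begin{equation}\label{Frullani}
\begin{split}
-\int\Psi(s)\sum_{I\subset\{1,\dots,m\}}(-1)^{|I|}\log\Bigl(\sum_js_j\alpha_j+\sum_{j\in I}s_j\alpha_j'\Bigr)d^\times s&=(\log2)^m\,\E\bigl[\Theta\,\Psi(\tau/\alpha')\bigr],\\
\Theta&=\exp\Bigl(-\sum_j\tau_j\Bigl(\frac{\alpha_j}{\alpha_j'}-1\Bigr)\Bigr).
\end{split}
\end{equation}
Here $s_1=1$ and $d^\times s=\prod_{j\ge2}ds_j/s_j$. Indeed, by Frullani's integral the alternating sum equals $-\int_0^\infty\prod_je^{-ts_j\alpha_j}(1-e^{-ts_j\alpha_j'})\,dt/t$, and one substitutes $\tau_j=ts_j\alpha_j'$.

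\begin{lem}\label{injective}
The operator $\cK$ is injective.
\end{lem}
\begin{proof}
Suppose that $\cK\phi=0$. By continuity, $\int\phi(b)\log(\int fe^{-b})\PP(db)$ has the same value for all positive $f\in C(\mathbb{T})$. Let $f$ tend to $\sum_js_j\delta_{x_j}$. Apply \eqref{Frullani} with $\alpha_j=\alpha_j'=e^{-b(x_j)}$ and $\Psi(s)=\prod_js_j^{it_j}$, where $\sum_jt_j=0$. This gives
\[
\prod_j\E[\tau_j^{it_j}]\int\phi(b)e^{i\sum_jt_jb(x_j)}\PP(db)=0.
\]
The product is nonzero for almost all $t$. So the integral vanishes for all $t$ and all points $x_j$, whence $\phi=0$.
\end{proof}

We call a unit vector $\phi\in H_p$ a \emph{Bethe state} if it is a common eigenvector,
\[
\cL\phi=\Lambda\phi,\qquad\cK\phi=\kappa\phi,\qquad R(u)\phi=r(u)\phi\quad(u\in\R).
\]
Then $\kappa\ne0$. We put $\zeta=\sqrt{2\pi L}/\kappa$ and define $Q^\pm$ by $\cQ^\pm(z)\phi=\kappa Q^\pm(z)\phi$. It is convenient to work with the shifted functions
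\begin{equation}\label{apm}
a_\pm(z):=Q^\pm(z-\hf)=1+\zeta\int_0^\infty e^{-zu}g_L(u)r_\pm(u)\,du,\qquad r_\pm(u)=\frac{r(\pm u)}{1-e^{-u}}.
\end{equation}
Proposition \ref{Baxter}{\bf (ii)} gives $|r_\pm|\le2$. Theorem \ref{opWr} becomes
\begin{equation}\label{aWr}
a_+(z)a_-(-z)-a_+(1+z)a_-(1-z)=\Omega(z):=\zeta e^{Lz^2/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $N\subset H_p$ be an eigenspace of $\cL$. It is finite-dimensional. By Lemma \ref{generator} and Proposition \ref{Baxter}{\bf (iii)}, it is stable under $\cK$ and $\cK R(u)$. Since $\cK$ is injective, it maps $N$ onto $N$, and so $N$ is also stable under $R(u)$. Therefore $N$ contains a Bethe state.

For this state, property {\bf (a)} of Definition \ref{Bethepair} follows from \eqref{apm} and the Riemann-Lebesgue lemma. Property {\bf (b)} is \eqref{aWr}. By Lemma \ref{generator},
\[
\kappa^{-1}r(u)=-ipu-(\Lambda+\hf p^2)u^2+O(u^3).
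\]
Substitution in \eqref{Qop} gives $Q^\pm(x)=1\mp ipx^{-1}-(\Lambda+\frac12p^2)x^{-2}+O(x^{-3})$, which is {\bf (c)}.
\end{proof}

\section{Slow states}\label{sect6}

Fix $c_0>0$, and call a Bethe state \emph{slow} if $\re\Lambda\ge-c_0L^{-3/2}$. In this section and the next, $\phi$ is a slow state and $L$ is large. The positive constants $c$ and $C$ depend only on $c_0$. Our aim is to prove that $\zeta$ is bounded. In this section we obtain two rough estimates from the fact that $\phi$ hardly depends on the small scales of $h$.

By \eqref{known} we have $\cE(\phi)\le c_0L^{-3/2}$. Put $\sigma=L^{1.4}$ and $T=e^{\sigma\cL_0}$. The spectral theorem and the Gaussian logarithmic Sobolev inequality give
\begin{equation}\label{smooth}
\|T\phi-\phi\|^2\le\sigma\cE(\phi)\le CL^{-0.1},\qquad\int|\phi|^2\log|\phi|^2d\PP\le CL^2\cE(\phi)\le CL^{0.5}.
\end{equation}
Mehler's formula reads $T\psi(h)=\E\psi(h_\sigma+N)$. Here $h_\sigma=e^{\sigma\partial^2/2}h$, and $N$ is Gaussian with variance $(1-e^{-\sigma k^2})/k^2$ in the Fourier mode $k$. The Cameron-Martin formula and the inequality $k^2/(e^{\sigma k^2}-1)\le1/\sigma$ give
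\begin{equation}\label{CM}
|T\psi(h')-T\psi(h)|^2\le\bigl(e^{\|h'-h\|^2/\sigma}-1\bigr)\,T|\psi|^2(h),
\end{equation}
where the norm is that of $L^2(\mathbb{T})$ modulo constants.

Put $\delta=L^{-0.05}$ and
\[
\cG=\{h \mid |h(x)-h(y)|\le\delta|x-y|+L^{0.1}\ \text{ for all }x,y\in\mathbb{T}\}.
\]

\begin{lem}\label{good}
We have $\PP(\cG^c)\le CL^{-1}$ and $\int_{\cG^c}|\phi|^2d\PP\le CL^{-0.1}$.
\end{lem}
\begin{proof}
With probability $1-O(L^{-1})$, all increments of a Brownian bridge satisfy
\[
|h(x)-h(y)|\le(1+|x-y|)^{1/2}\log L\le\hf\delta|x-y|+L^{0.1}.
\]
The same holds for $N$, whose covariance is smaller. Hence $T1_{\cG^c}\le CL^{-1}$ outside the event $\mathcal{B}=\{\sup|h_\sigma'|>\delta/2\}$.

The Gaussian process $h'_\sigma$ has variance $O(\sigma^{-1/2})$, so $\PP(\mathcal{B})\le e^{-cL^{0.6}}$. The entropy inequality and \eqref{smooth} give $\int_{\mathcal{B}}|\phi|^2\le CL^{0.5}/L^{0.6}$. Finally $\int_{\cG^c}|T\phi|^2\le\int|\phi|^2T1_{\cG^c}$, and by \eqref{smooth} we may replace $T\phi$ by $\phi$.
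\end{proof}

\begin{prop}\label{near1}
For $|u|\ge L/2$ we have $|r(u)-1|\le CL^{-0.05}$.
\end{prop}
\begin{proof}
Put $h'=\log G_u^\beta e^h$. By Proposition \ref{Baxter}{\bf (i)}, $h'$ has law $\PP$ and $r(u)=\E[\overline{\phi(h)}\phi(h')]$. If $h,\beta\in\cG$, then \eqref{Gu} shows that $h'-h$ is constant up to an error $O(L^{0.1})$. On this event $\|h'-h\|^2/\sigma\le CL^{-0.2}$.

We now restrict the expectation to this event, and replace $\phi(h')$ successively by $T\phi(h')$, $T\phi(h)$ and $\phi(h)$. By Lemma \ref{good}, \eqref{smooth} and \eqref{CM}, each step costs $O(L^{-0.05})$.
\end{proof}

\begin{prop}\label{rough}
We have $|\zeta|\le\exp(CL^{0.9})$.
\end{prop}
\begin{proof}
We make the proof of Lemma \ref{injective} quantitative. Let $m=\lceil L^{0.8}\rceil$, $\omega=L/m$ and $x_j=j\omega$. Put $\eta_j(x)=e^{-4\delta|x-x_j|}$. Let $\chi_j$ be the piecewise linear function equal to $1$ for $|x-x_j|\le\omega$ and to $0$ for $|x-x_j|\ge2\omega$. For $s\in(0,\infty)^m$ and $I\subset\{1,\dots,m\}$ define
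\[
k_{s,I}=\log\Bigl(\sum_js_j\eta_j+\sum_{j\in I}s_j\eta_j\chi_j\Bigr).
\]
Then $|k_{s,I}'|\le5\delta$. Let $\beta$ and $b$ be independent with law $\PP$. The Cameron-Martin formula gives $\E|\phi(\beta+k_{s,I})|\le e^{13L^{0.9}}$.

The equation $\cK\phi=\kappa\phi$ says that $\kappa\phi(h)+\int\phi(b)\log X(h,b)\PP(db)$ is constant almost everywhere. We evaluate it at $h=\beta+k_{s,I}$ and take the alternating sum over $I$. We then apply \eqref{Frullani} with
\[
\alpha_j=\int e^{\beta-b}\eta_j,\qquad\alpha_j'=\int e^{\beta-b}\eta_j\chi_j,\qquad
\Psi(s)=\overline{T\phi^\flat(\hat b)}\;1_{\{\max_j|\log(s_j/s_1)|\le L\}}.
\]
Here $\hat b$ is the piecewise linear loop with $\hat b(x_j)=\beta(x_j)+\log s_j$. The function $\phi^\flat$ equals $\phi$ where $|\phi|\le e^{L^{0.55}}$ and vanishes elsewhere. We obtain
\begin{equation}\label{test}
(\log2)^m\bigl|\E[\phi(b)\Theta\Psi(\tau/\alpha')]\bigr|\le|\kappa|\,(4L)^me^{L^{0.55}+13L^{0.9}}.
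\end{equation}
It suffices to prove that the expectation on the left tends to $1$.

Let $o_j$ be the sum of the oscillations of $b$ and $\beta$ on $|x-x_j|\le2\omega$, and put $U^2=\sum_j(o_j^2+\log^2\tau_j)$. For $s=\tau/\alpha'$ we have $|\hat b(x_j)-b(x_j)|\le|\log\tau_j|+o_j+C\log L$. Consequently
\[
\|\hat b-b\|^2\le C\omega(U^2+m\log^2L).
\]
The seminorm $(\sum_jo_j^2)^{1/2}$ has mean $O(L^{1/2})$ and is $C\omega^{1/2}$-Lipschitz for the Cameron-Martin norm. Furthermore
\[
\Bigl(\sum_j\log^2\tau_j\Bigr)^{1/2}\le4m^{1/2}\log L+\sum_j(|\log\tau_j|-4\log L)_+ ,
\]
and $\E\exp\frac12(|\log\tau_j|-4\log L)_+\le1+CL^{-4}$. By Gaussian concentration and Markov's inequality, the event $U>L^{0.57}$ has probability at most $Ce^{-cL^{0.57}}$. Since $|\Psi|\le e^{L^{0.55}}$, its contribution to the expectation is $o(1)$.

On the event $U\le L^{0.57}$ we have $\|\hat b-b\|^2/\sigma\le CL^{-0.06}$. By \eqref{CM} we may replace $T\phi^\flat(\hat b)$ by $T\phi^\flat(b)$. By both parts of \eqref{smooth} we may then replace it by $\phi(b)$. The error is $o(1)$, and we are left with $\E[|\phi(b)|^2\Theta']$, where $\Theta'\in[0,1]$ is the product of $\Theta$ and the two indicator functions.

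Suppose that $b,\beta\in\cG$ and that $|\log\tau_j|\le4\log L$ for all $j$. Then both indicators equal $1$, and
\[
\alpha_j/\alpha_j'-1\le CL\exp(4L^{0.1}-2\delta\omega)\le\exp(-L^{0.15}).
\]
So $\Theta'=1-o(1)$ on this event. By Lemma \ref{good}, the complement of the event has weight $o(1)$ with respect to $|\phi(b)|^2$.
\end{proof}

\section{Confinement of the Bethe roots}\label{sect7}

In this section we use the Wronskian relation to improve Proposition \ref{rough} to a uniform bound.

\begin{prop}\label{bounded}
For slow states $|\zeta|\le C$.
\end{prop}

For the proof we may assume that $\mu:=\log|\zeta|\ge2$. Put $M=L^{0.95}$. By \eqref{apm} and Proposition \ref{rough},
\begin{equation}\label{upper}
\log|a_\pm(z)|\le M+\hf L\bigl(\min(\re z,0)\bigr)^2 .
\end{equation}
Write $B(z)=a_+(1+z)a_-(1-z)$. By a \emph{root} we mean a zero $v$ of $a_+$ or of $a_-$ with $\re v>0$. There are finitely many roots, and we count them with multiplicity. By symmetry it suffices to carry out all estimates for $a_+$.

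At a zero $v=x+iy$ of $a_+$ with $x>0$, equation \eqref{aWr} gives $|\Omega(v)|=|B(v)|$. By \eqref{upper} this implies
\begin{equation}\label{parabola}
y^2\ge x^2-(x-1)_+^2-4M/L .
\end{equation}

\begin{lem}\label{disc}
We have $a_\pm(x)=1+O(L^{-0.05})$ for real $x\ge3/4$. There is a constant $y_0>0$ such that $\frac12\le|B(z)|\le2$ for $|z|\le y_0$.
\end{lem}
\begin{proof}
Let $x\ge3/4$. By \eqref{upper} we have $|B(x)|\le e^{-L/5}|\Omega(x)|$. By \eqref{apm} and Proposition \ref{near1},
\[
\frac{a_-(-x)}{\Omega(x)}=\frac1{\Omega(x)}+\int_0^\infty g_L(u-Lx)r_-(u)\,du=1+O(L^{-0.05}).
\]
The first claim now follows from \eqref{aWr}.

By \eqref{parabola} there are no roots in $|z-1|\le1/4$. The Borel-Carath\'eodory inequality gives $|\log a_\pm|\le CM$ in $|z-1|\le1/5$. On the real diameter of this disc $|\log a_\pm|\le CL^{-0.05}$. By the two-constants theorem, $|\log a_\pm|\le CL^{-0.02}$ in a disc of fixed radius around $1$.
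\end{proof}

\begin{lem}\label{minmod}
Let $t\ge1$. There are at most $CMt$ roots with $\re v\ge1/8$ and $|v|\le2t$. For $\re z\ge1/4$ and $|z|\le t$,
\[
\log|a_\pm(z)|\ge-CMt-\sum_{v:\,|z-v|<1/8}\log\frac1{|z-v|}.
\]
\end{lem}
\begin{proof}
The function $M-\log|a_+|$ is nonnegative and superharmonic in the right half-plane. By Lemma \ref{disc} it is at most $2M$ at the point $4t$. It is the sum of a nonnegative harmonic function and of the Green functions $G(z,v)=\log|(z+\bar v)/(z-v)|$ of the zeros of $a_+$.

By Harnack's inequality, the harmonic part at $z$ is at most $Ct$ times its value at $4t$. For $|v|>2t$ we have $G(z,v)\le CG(4t,v)$. For $|v|\le2t$ we have
\[
tG(4t,v)\ge c\re v,\qquad G(z,v)\le\log\Bigl(1+\frac{2\re v}{|z-v|}\Bigr).
\]
Both claims follow by summation over $v$.
\end{proof}

The next lemma excludes long strings of roots near the real axis.

\begin{lem}\label{strings}
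A root $v=x+iy$ with $x\ge1$ satisfies $y^2\ge x^2-\frac14-\frac x{10}$.
\end{lem}
\begin{proof}
We may assume that $a_+(v)=0$ and $|y|\le x$. Choose the integer $n\ge0$ with $x-n\in[\frac12,\frac32)$. Dividing \eqref{aWr} by $a_+(z)a_+(z+1)$ and telescoping gives
\[
\frac{a_-(1-z)}{a_+(z)}=\frac{a_-(n+1-z)}{a_+(z-n)}+\sum_{j=1}^n\frac{\Omega(z-j)}{a_+(z-j)a_+(z-j+1)}.
\]
We estimate the right side on the circle $|z-v|=\epsilon:=1/100$. There we have, for $1\le j\le n$,
\[
\log|a_-(n+1-z)|\le M+L/8+\epsilon L,\qquad\log|\Omega(z-j)|\le\log|\Omega(v)|-\hf Lx+2\epsilon Lx .
\]
By Lemma \ref{minmod} with $t=2x$, we have $-\log|a_+(z-j)|\le CMx+N(z)$ for $0\le j\le n$. Here $N(z)$ is the sum of $-\log|z-j-v'|$ over all $j$ and all roots $v'$ with $|z-j-v'|<1/8$. Each root occurs for at most one $j$, so the mean of $N$ over the circle is at most $CMx$.

Since $\log|a_-(1-z)|$ is subharmonic, we conclude that
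\[
\log|\Omega(v)|=\log|B(v)|\le CMx+2\epsilon Lx+\max\bigl(L/8,\ \log|\Omega(v)|-\hf Lx\bigr).
\]
As $M=o(L)$, this forces $\log|\Omega(v)|\le L/8+Lx/20$. The claim follows because $|\zeta|\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Put $f(z)=a_+(z)\overline{a_-(\bar z)}$. By \eqref{aWr},
\[
w(y):=\log\Bigl|\frac{f(iy)}{f(1+iy)}\Bigr|=\log\Bigl|1+\frac{\Omega(iy)}{B(iy)}\Bigr|.
\]
For fixed $L$ this function has Gaussian decay. For a root $v$ let $I_v=[(\re v-1)_+,\re v]$. The Poisson-Jensen formula for $f(z)/f(z+1)$ in the right half-plane gives, as $x\to+\infty$,
\[
\log\Bigl|\frac{f(x)}{f(x+1)}\Bigr|=\frac{d_0}x+\frac{d_2}{x^3}+O(x^{-5}),
\]
where
\[
d_0=\frac1\pi\int w\,dy-2\sum_v|I_v|,\qquad d_2=-\frac1\pi\int y^2w\,dy-2\sum_v\int_{I_v}\bigl(s^2-(\im v)^2\bigr)ds.
\]
On the other hand, $\log|f(x)|=-2x^{-2}\re\Lambda+O(x^{-3})$ by Definition \ref{Bethepair}{\bf (c)}. Summing the first expansion over $x,x+1,\dots$ shows that $d_0=0$ and $d_2=-4\re\Lambda$. With $Y=\sqrt{2(\mu-1)/L}$ we obtain
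\begin{equation}\label{sumrule}
\re\Lambda=\frac1{4\pi}\int(y^2-Y^2)w(y)\,dy-\frac12\sum_v\int_{I_v}\bigl((\im v)^2-Y^2-s^2\bigr)ds .
\end{equation}
Note that $Y\to0$ by Proposition \ref{rough}.

We claim that every integral over $I_v$ is nonnegative. Let $v=x+iy$. If $|v|\le y_0$, then $|\Omega(v)|\le2$ by Lemma \ref{disc}, so $y^2\ge x^2+Y^2$. If $|v|>y_0$ and $x\le1$, the mean of $s^2$ over $I_v$ is $x^2/3$, and the claim follows from \eqref{parabola}. If $x>1$, this mean is $x^2-x+\frac13$, and the claim follows from Lemma \ref{strings}. Moreover, \eqref{parabola} shows that the integral is at least $c(1+y^2)$ when $|x-1|<1/L$.

Next consider $|y|\ge y_0$. Lemma \ref{minmod} gives
\[
-\log|B(iy)|\le CM(1+|y|)\log L+\sum_v\log_+\frac1{L|1+iy-v|},
\]
with the sum over the zeros of $f$. Since $M\log L=o(L)$, it follows that $w(y)$ is at most $e^{-Ly^2/4}$ plus the same sum. Therefore
\[
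\int_{|y|\ge y_0}(y^2-Y^2)w\,dy\le e^{-cL}+\frac CL\sum_{|\re v-1|<1/L}\bigl(1+(\im v)^2\bigr).
\]
The last term is absorbed by the contribution of the same roots to \eqref{sumrule}.

Finally, Lemma \ref{disc} gives $w(y)\ge\frac12L(Y^2-y^2)-2$ for $|y|\le Y$. It also gives $w(y)\le6e^{-L(y^2-Y^2)/2}$ for $Y\le|y|\le y_0$. Substitution in \eqref{sumrule} yields
\[
-c_0\le L^{3/2}\re\Lambda\le-c\mu^{5/2}+C\mu^{3/2}.
\]
Hence $\mu$ is bounded.
\end{proof}

\section{The limit of the Bethe ansatz equations}\label{sect8}

We identify $L^2(\PP)$ with the corresponding space for $L=1$ by means of $h(x)=\sqrt L\,h_1(x/L)$. Laplace's method and dominated convergence give
\begin{equation}\label{Klimit}
L^{-1/2}\cK\to\cK_\infty\qquad(L\to\infty)
\end{equation}
in Hilbert-Schmidt norm, where $\cK_\infty$ is the compression to $H$ of the kernel $-\max(h-b)$. In particular $|\zeta|\ge c$ for all Bethe states when $L$ is large. In view of Proposition \ref{bounded}, Theorem \ref{main2}{\bf (ii)} is a consequence of the following result, in which the states are not assumed to be slow.

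\begin{prop}\label{limit}
Consider a sequence of Bethe states with $L\to\infty$ and $\zeta\to e^\nu$, where $|\im\nu|\le\pi$. Then there is a limit solution $(\nu,A^+,A^-)$ such that, along a subsequence, $L^{3/2}\Lambda\to E(\nu,A^+,A^-)$ and $Lp/2\pi=\sum_{A^+}j-\sum_{A^-}j$.
\end{prop}
\begin{proof}
Put $q_L^\pm(z)=a_\pm(z/\sqrt L)$. By \eqref{apm} and \eqref{aWr},
\begin{gather*}
q_L^\pm(z)=1+\zeta\int_0^\infty e^{-zu}g_1(u)r_\pm(\sqrt Lu)\,du,\\
q_L^+(z)q_L^-(-z)=q_L^+(\sqrt L+z)q_L^-(\sqrt L-z)+\zeta e^{z^2/2}.
\end{gather*}
The first formula gives $|q_L^\pm(z)-1|\le C/\re z$ for $\re z>0$. So the zeros of $q_L^\pm$ in the closed right half-plane have bounded real part. By the second formula they satisfy $|\zeta e^{z^2/2}|\ge\frac12$. Hence they lie in a fixed disc $|z|<z_0-1$.

Pass to a subsequence along which $r_\pm(\sqrt L\,\cdot)$ converge weakly-$*$ in $L^\infty$. Then $q_L^\pm$ converge locally uniformly to entire functions $q^\pm$. These tend to $1$ at infinity in the closed right half-plane, and
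\[
q^+(z)q^-(-z)=1+e^{\nu+z^2/2}.
\]
A particular solution is the Wiener-Hopf factor $q^+=q^-=q_\nu$, where
\[
q_\nu(z)=\exp\Bigl(\frac1{2\pi}\int_\R\frac{w_\nu(y)}{z-iy}\,dy\Bigr)\qquad(\re z>0).
\]
It extends to an entire function whose zeros are the points $-v_j$, all simple. For $|\im\nu|=\pi$ it is the locally uniform limit from the interior of the strip.

The meromorphic function $q^+(z)/q_\nu(z)=q_\nu(-z)/q^-(-z)$ tends to $1$ at infinity, so it is rational. Its zeros are simple and lie among the $v_j$. Its poles are simple and lie among the $-v_j$. Hence
\[
q^+(z)=q_\nu(z)\frac{\prod_{j\in A^+}(z-v_j)}{\prod_{j\in A^-}(z+v_j)},\qquad|A^+|=|A^-|.
\]
Consequently $\log q^+(x)=c_0x^{-1}+c_1x^{-2}+c_2x^{-3}+O(x^{-4})$ with
\[
c_0=F_0(\nu)-\sum_{A^+}v_j-\sum_{A^-}v_j,\quad c_1=-2\pi i\Bigl(\sum_{A^+}j-\sum_{A^-}j\Bigr),\quad c_2=-2E(\nu,A^+,A^-).
\]

It remains to compare these coefficients with those at finite $L$. For $|z|\ge z_0$ define
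\[
\Phi_L(z)=\log\frac{q_L^+(z)}{q_L^+(\sqrt L+z)}\quad(\re z>0),\qquad\Phi_L(z)=\log\frac{q_L^-(\sqrt L-z)}{q_L^-(-z)}\quad(\re z<0),
\]
with the branches that vanish at infinity. Take $z_0$ large. Then the jump $w_L(y)$ of $\Phi_L$ at $iy$ is $O(e^{-y^2/2})$ uniformly in $L$, and it converges to $w_\nu(y)$. By Cauchy's formula $\Phi_L(x)$ has an asymptotic expansion $\sum_nc_n(L)x^{-n-1}$, with
\[
c_n(L)=\frac1{2\pi i}\oint_{|z|=z_0}z^n\Phi_L(z)\,dz+\frac1{2\pi}\int_{|y|>z_0}(iy)^nw_L(y)\,dy .
\]
The same formula holds for the limit. On the circle $\Phi_L$ converges up to an additive constant in $2\pi i\Z$, which does not affect the integral. Thus $c_n(L)\to c_n$.

Finally $\log Q^+(x)=\sum_{j\ge0}\Phi_L\bigl(\sqrt L(x+\frac12+j)\bigr)$. Comparison with Definition \ref{Bethepair}{\bf (c)} gives $c_0(L)=0$, $c_1(L)=-iLp$ and $c_2(L)=-2L^{3/2}\Lambda$.
\end{proof}

\section{The impenetrable gas}\label{sect9}

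In this section we prove Theorem \ref{main2}{\bf (iii)}. The eigenvalues of $\cK_\infty$ are found from the partition function of the impenetrable Bose gas. We compute this partition function by Girardeau's equivalence with free fermions, see \cite{Gi} and \cite[Sect. 3]{EOS}. All loops in this section have period $1$.

\begin{prop}\label{exist}
If $(\nu,A^+,A^-)$ is a limit solution, then $\sqrt{2\pi}e^{-\nu}$ is an eigenvalue of $\cK_\infty$.
\end{prop}
\begin{proof}
For $s\in\C$ let $N_s$ be the Hilbert-Schmidt operator with kernel $e^{-s\max(h-b)}$. For $m\ge2$ we have $\operatorname{Tr}N_s^m=\E e^{-s\ell_m}$, where $\ell_m=\sum_{j\in\Z/m\Z}\max(b_j-b_{j+1})$ and the $b_j$ are independent with law $\PP$.

Let $mZ_m(\ell)$ be the $W^{\otimes m}$-measure of the set of loops with $\varphi_1<\dots<\varphi_m<\varphi_1+\ell$ and $\varphi_1(0)\in[0,\ell)$. Integration over the means of the loops gives
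\[
Z_m(\ell)=\frac{\ell}{(2\pi)^{m/2}m!}\,\E(\ell-\ell_m)_+^{m-1}.
\]
Fix $\nu'$ with $|\im\nu'|<\pi$. The regularized determinant $D(s)=\det_2\bigl(1-e^{\nu'}N_s/(\sqrt{2\pi}s)\bigr)$ is holomorphic for $s\ne0$. For large $\re s$, the preceding formulas give
\begin{equation}\label{logder}
\frac{D'(s)}{D(s)}=\int_0^\infty e^{-s\ell}\sum_{m\ge2}e^{m\nu'}Z_m(\ell)\,d\ell .
\end{equation}

The reflection principle for the affine Weyl group of type $A_{m-1}$ gives
\[
Z_m(\ell)=\frac1{m!}\int_0^1d\theta\int_{[0,\ell)^m}\det\Bigl(\sum_{n\in\Z}e^{2\pi in\theta}g_1(x_i-x_j+n\ell)\Bigr)_{i,j}dx.
\]
The integral over $\theta$ restricts the translations to the co-root lattice. By Fredholm's expansion,
\[
1+\sum_{m\ge1}e^{m\nu'}Z_m(\ell)=\int_0^1\exp\Bigl(\sum_{k\in2\pi(\Z+\theta)/\ell}w_{\nu'}(k)\Bigr)d\theta .
\]
Integration by parts and the residue theorem show that $\int w_{\nu'}(y)e^{ity}dy=-\frac{2\pi}t\sum_je^{-tv_j(\nu')}$ for $t>0$. By Poisson summation, the integrand above therefore equals
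\[
e^{\ell F_0(\nu')}\prod_{j\in\Z}\bigl(1-e^{2\pi i\theta-\ell v_j(\nu')}\bigr)\bigl(1-e^{-2\pi i\theta-\ell v_j(\nu')}\bigr).
\]
Its integral over $\theta$ is $\sum_Ae^{\ell s_A(\nu')}$. Here $A$ runs over all pairs $(A^+,A^-)$ of finite sets of equal cardinality, and $s_A=F_0-\sum_{A^+}v_j-\sum_{A^-}v_j$. This series converges absolutely for $\ell>0$.

Now split the integral \eqref{logder} at $\ell=1$. Up to a function holomorphic for $s\neq0$, we obtain
\[
\frac{D'(s)}{D(s)}=\sum_A\frac{e^{s_A-s}}{s-s_A}.
\]
All residues are positive. So $D(s_A)=0$ whenever $s_A\ne0$. This means that $s^{-1}N_s$ has the eigenvalue $\sqrt{2\pi}e^{-\nu'}$ at $s=s_A(\nu')$.

For the given limit solution we have $s_A(\nu)=0$. The holomorphic function $s_A$ is not identically zero, since its real part tends to $+\infty$ along the positive axis. We can thus let $\nu'\to\nu$ with $s=s_A(\nu')\ne0$. Let $\psi_s$ be corresponding unit eigenvectors. As $s\to0$, the operator $s^{-1}(N_s-\Pi)$ converges in norm to the operator with kernel $-\max(h-b)$. Hence $\Pi\psi_s\to0$ and $(\cK_\infty-\sqrt{2\pi}e^{-\nu})(1-\Pi)\psi_s\to0$. Since $\cK_\infty$ is compact, the proposition follows.
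\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\bf (iii)}]
By Proposition \ref{exist} and \eqref{Klimit}, the operator $\cK$ has eigenvalues $\kappa$ with $\sqrt{2\pi L}/\kappa\to e^\nu$. The corresponding eigenspace is finite-dimensional and is stable under translations and under all $R(u)$. It therefore contains a common eigenvector of these operators. By Lemma \ref{generator} this vector is a Bethe state, and Proposition \ref{limit} applies.
\end{proof}

\section{The spectral gap}\label{sect10}

In this section we complete the proof of Theorem \ref{main2} by comparing the energies of all limit solutions.

Write $\nu=\mu+i\theta$ and $t_j=(2j+1)\pi-\theta$. Then $\re v_j=x(|t_j|)$, where
\[
x(t)=x_\mu(t)=\bigl(\sqrt{\mu^2+t^2}-\mu\bigr)^{1/2}.
\]
Moreover $(\im v_j)^2=(\re v_j)^2+2\mu$, and $\im v_j$ has the sign of $t_j$.

Let $\mu>0$, and put $Y=\sqrt{2\mu}$ and $s=y^2/2-\mu$. We have $|s|\ge Y(|y|-Y)$ for $|y|\geq Y$, and $|s|\ge\frac12Y(Y-|y|)$ for $|y|\le Y$. Hence $\int e^{-c|s|}dy\le6/(cY)$ for $c>0$. Since $0\le w_\mu-(-s)_+\le e^{-|s|}$, this gives
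\begin{equation}\label{F0bound}
0\le F_0(\mu)-\frac{Y^3}{3\pi}\le\frac3{\pi Y}.
\end{equation}
On the real axis $F_0(\mu)$ increases and $x_\mu(\pi)$ decreases. By \eqref{F0bound},
\[
F_0(3)<2<2x_3(\pi),\qquad F_0(3.75)>2.15>2x_{3.75}(\pi).
\]
So $\mu_*$ exists, is unique, and satisfies $3<\mu_*<3.75$. We call $(\mu_*,\{0\},\{-1\})$ and $(\mu_*,\{-1\},\{0\})$ the \emph{fundamental} solutions. By \eqref{gammastar} their energy is $-\gamma_*$.

\begin{prop}\label{lowest}
We have $0<\gamma_*<9$. Every limit solution which is not fundamental satisfies $\re\nu>4.5$ and $\re E<-9$.
\end{prop}
\begin{proof}
Let $(\nu,A^+,A^-)$ be a limit solution. By complex conjugation, which replaces $j$ by $-1-j$, we may assume that $0\le\theta\le\pi$. We first show that
\begin{equation}\label{imbound}
0\le\im F_0(\nu)\le\im v_0 .
\end{equation}
By continuity we may take $t=\pi-\theta\in(0,\pi)$. From $\sin t\le t$ and $t\sin t\le4\sin^2(t/2)$ we get
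\[
0\le\arg(1+e^{i\theta-s})=\int_s^\infty\frac{\sin t\,du}{2(\cosh u-\cos t)}\le\int_s^\infty\frac{t\,du}{u^2+t^2}=\arg(y^2+v_0^2).
\]
Integration over $y$ gives \eqref{imbound}, because $\int\log(1+v_0^2/y^2)dy=2\pi v_0$.

If $\theta=\pi$ and $\mu\le0$, then $F_0(\nu)<0$, which contradicts \eqref{limBAE}. In all other cases $\im v_0>0$, and either $\im F_0(\nu)>0$, or else $\theta=0$ and $F_0(\nu)>0$. In particular the sets $A^\pm$ are nonempty. By \eqref{imbound} and the imaginary part of \eqref{limBAE}, the set $A^+\cup A^-$ contains both a negative and a nonnegative index. Hence $x(\pi)\le\re F_0(\nu)\le F_0(\mu)$. This forces $\mu>0$, since $F_0(\mu)<1<x_\mu(\pi)$ for $\mu\le0$.

For $\mu>0$ the function $x(t)$ is concave with $x(0)=0$, being the inverse of $x\mapsto x\sqrt{x^2+2\mu}$. We distinguish three cases.

Suppose that $|A^\pm|=1$ and that the nonnegative index is $0$. Then the right side of \eqref{limBAE} has imaginary part at most $0$. Equality holds only if $\theta=0$ and the other index is $-1$. By \eqref{imbound} the solution is fundamental.

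Suppose that $|A^\pm|=1$ and that the nonnegative index is at least $1$. Then the real part of the right side of \eqref{limBAE} is at least $x(3\pi-\theta)+x(\pi+\theta)$.

Suppose that $|A^\pm|\ge2$. Then this real part is at least $2x(\pi-\theta)+2x(\pi+\theta)$. By subadditivity it is again at least $x(3\pi-\theta)+x(\pi+\theta)$.

By concavity, every non-fundamental solution thus satisfies $F_0(\mu)\ge x_\mu(3\pi)+x_\mu(\pi)$. At $\mu=4.5$ the left side is at most $10/\pi<3.2$ by \eqref{F0bound}, whereas the right side exceeds $3.4$. By monotonicity $\mu>4.5$.

We now estimate the energies. We have $\re v_j^3=-2(\re v_j)^3-6\mu\re v_j$. Together with \eqref{limBAE} this gives
\[
\re E=\frac1{2\pi}\int s\re w_\nu\,dy-\frac13\sum(\re v_j)^3,
\]
where the sum runs over $A^+$ and $A^-$. Since $|s|\,|\re w_\nu-(-s)_+|\le|s|/(e^{|s|}-1)\le e^{-|s|/2}$, it follows that
\[
\Bigl|\re E+\frac{2Y^5}{15\pi}+\frac13\sum(\re v_j)^3\Bigr|\le\frac6{\pi Y}.
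\]
For a non-fundamental solution $Y>3$, and so $\re E<-10.3+0.7<-9$. For the fundamental solutions $6<Y^2<7.5$ and $\re v_0<x_3(\pi)<1.2$. Hence $3.7-0.8<\gamma_*<6.6+1.2+0.8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\bf (i)}]
By Proposition \ref{lowest}, the only limit solutions with $\nu=\mu_*$ are the fundamental ones. Part {\bf (iii)} therefore gives $\limsup L^{3/2}\gamma(L)\le\gamma_*$. Consequently part {\bf (ii)} applies to the eigenvalues of $\cL|_H$ with largest real part. Every limit point of $-L^{3/2}\gamma(L)$ is thus the real part of the energy of a limit solution. By Proposition \ref{lowest} it is at most $-\gamma_*$. Hence $L^{3/2}\gamma(L)\to\gamma_*$.
\end{proof}

\end{document}
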